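\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathsf m}
\newcommand{\msc}{\mathsf m_{\mathrm{sc}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ii}{\mathrm i}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The least singular value and level repulsion of dense random regular graphs}
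\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be the adjacency matrix of a uniformly random $d$-regular graph on
$n$ vertices, with $p=d/n$ bounded away from $0$ and $1$. We determine the
distribution function of its least singular value up to a factor $1+o(1)$
at every scale down to $e^{-cn}$. In particular,
\[
 \P\big(s_{\min}(A)\le\varepsilon\sqrt{p(1-p)/n}\big)
 \le(2/\pi+o(1))\varepsilon+e^{-cn},
\]
and the constant $2/\pi$ is sharp. We also show that a bulk interval of
length $\varepsilon/\sqrt n$ contains $k$ eigenvalues with probability at most
$C\varepsilon^{k(k+1)/2}+e^{-cn}$, and that the spectrum is simple with
probability at least $1-e^{-cn}$.
\end{abstract}

\maketitle

\section{Introduction}

Choose a simple $d$-regular graph on $[n]$ uniformly at random and call its
adjacency matrix $A$. We fix $\alpha\in(0,1/2)$ and assume throughout that
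$n$ is large and
\begin{equation}\label{eq:dense}
 \alpha(n-1)\le d\le(1-\alpha)(n-1),\qquad nd\text{ even}.
\end{equation}
Put $p=d/n$ and $\sigma=\sqrt{p(1-p)}$. Let $\lambda_2,\dots,\lambda_n$ be the
eigenvalues of $A$ on $\one^\perp$, and let $N(E,\eta)$ count those in
$[E-\eta,E+\eta]$. The semicircle density and its bulk are
\[
 \rho(E)=\frac{\sqrt{4\sigma^2n-E^2}}{2\pi\sigma^2},\qquad
 \mathcal B_\kappa=\{E:|E|\le(2-\kappa)\sigma\sqrt n\},\quad 0<\kappa<1.
\]
Let $\mathrm{Sine}_1$ be the bulk limit of the Gaussian orthogonal ensemble
(GOE), with intensity one. Write $\Phi(\varepsilon)$ for the probability that
it has a point in $[-\varepsilon,\varepsilon]$. Then
$\Phi(\varepsilon)\le2\varepsilon$, and $\Phi(\varepsilon)\sim2\varepsilon$ as
$\varepsilon\to0$.

\begin{theorem}\label{thm:main}
There is $c=c(\alpha,\kappa)>0$ such that
\[
 \P\big(s_{\min}(A-E)\le\varepsilon/\rho(E)\big)=(1+o(1))\,\Phi(\varepsilon),
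\]
uniformly over $\varepsilon\ge e^{-cn}$, $E\in\mathcal B_\kappa$ and $d$
satisfying \eqref{eq:dense}. In particular, uniformly over $\varepsilon\ge0$,
\begin{equation}\label{eq:ST}
 \P\big(s_{\min}(A)\le\varepsilon\sigma/\sqrt n\big)
 \le(2/\pi+o(1))\varepsilon+e^{-cn}.
\end{equation}
\end{theorem}

The second result gives level repulsion of every order on the same range of
scales. Its exponent is that of the GOE.

\begin{theorem}\label{thm:repulsion}
For each $k\ge1$ there are $C,c>0$, depending only on $\alpha,\kappa,k$, such
that for $E\in\mathcal B_\kappa$ and $\eta\ge0$,
\[
 \P(N(E,\eta)\ge k)\le C(\eta\sqrt n)^{k(k+1)/2}+e^{-cn}.
\]
For arbitrary real $E$ the same bound holds with $\eta n$ in place of
$\eta\sqrt n$.
\end{theorem}

\begin{corollary}\label{cor:gaps}
There are $C,c>0$, depending only on $\alpha,\kappa$, such that $A$ has simple
spectrum with probability at least $1-e^{-cn}$, and, for every
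$\varepsilon\ge0$, the probability that two eigenvalues in $\mathcal B_\kappa$
lie within $\varepsilon/n$ of each other is at most $C\varepsilon^2+e^{-cn}$.
\end{corollary}

Our starting point is the theorem of Song, Wang, Yin and Yu \cite{SWYY} that
$A$ is singular with probability at most $e^{-cn}$. This is the case
$\varepsilon=0$ of \eqref{eq:ST}; we do not use it in the proof. For fixed
$d\ge3$, nonsingularity with high probability is due to Huang \cite{Huang} and
M\'esz\'aros \cite{Mes}. For dense regular \emph{digraphs}, Jain, Sah and
Sawhney \cite{JSS} bounded the least singular value with an exponentially
small error.

Inequalities of the form \eqref{eq:ST} were conjectured by Spielman and Teng
\cite{ST} for matrices of independent signs. In that model Rudelson and
Vershynin \cite{RV} obtained the bound up to a constant, Sah, Sahasrabudhe and
Sawhney \cite{SSS} obtained it up to a factor $1+o(1)$, and He and Cheng
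\cite{HC} removed this factor. For symmetric matrices with independent
entries, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS,CJMS2} proved
the bound up to a constant, together with level repulsion with an exponent
linear in $k$. Other repulsion estimates for discrete entries appear in
\cite{NTV,Nguyen}. Optimal repulsion exponents, and the density of states at
arbitrarily small scales, are known for Wigner matrices with smooth entry
distributions \cite{ESY,BEYY,MS}. We have not found the analogue of
Theorem~\ref{thm:main}, or of Theorem~\ref{thm:repulsion} for $k\ge2$, in the
literature even for symmetric sign matrices.

To identify the function $\Phi$ we need bulk universality.

\begin{theorem}\label{thm:bulk}
For any sequences $d$ as in \eqref{eq:dense} and $E\in\mathcal B_\kappa$, the
point process $\sum_{i\ge2}\delta_{\rho(E)(\lambda_i-E)}$ converges in law to
$\mathrm{Sine}_1$.
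\end{theorem}

Bulk universality was proved for $n^c\le d\le n^{2/3-c}$ in \cite{BHKY,LSY},
for degrees down to a power of $\log n$ in \cite{BH}, and for fixed $d$ in
\cite{OAbulk}; see also \cite{HHW}. He \cite{He} proved a local law and edge
universality for dense graphs. We have not found the dense bulk statement in
the literature, so we include a proof. It covers only fixed $\varepsilon$ in
Theorem~\ref{thm:main}.

Two vertices have the same neighborhood with probability at least
$c\binom nd^{-1}$, so the range of $\varepsilon$ in Theorem~\ref{thm:main} is
optimal up to the value of $c$. We do not determine the best value. The sharp
singularity rate is known for sign matrices \cite{HSW,OAsym}, but our
argument does not give it for regular graphs. Nor do we prove a matching lower
bound in Theorem~\ref{thm:repulsion} for $k\ge2$.

\subsection{Notation}
We write $B=A-p\one\one^T$, so that $B\one=0$ and $B=A$ on $\one^\perp$.
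The Euclidean and operator norms are both $\|\cdot\|$, and $\|\cdot\|_\infty$
is the largest absolute value of an entry. We put $e(u)=e^{2\pi\ii u}$ and
$\T=\R/\mathbb Z$, and $\|v\|_\T$ is the Euclidean distance from $v$ to the
integer lattice. Brackets $\langle\cdot,\cdot\rangle$ are bilinear. For
$\Im z>0$, $P_z$ is the Cauchy law with center $\Re z$ and width $\Im z$.
Constants $C,c>0$ may change from line to line. In Sections~\ref{sec:basic}
and~\ref{sec:structure} they depend only on $\alpha$. Later they may also
depend on $\kappa$ and $k$.

\section{Proof overview}

As in \cite{SWYY}, we compress the matrix to the orthogonal complement of
differences of coordinate vectors. We use $k$ differences at once. Given the
compression $M$, the $k\times k$ Schur complement $S(x)$ is a quadratic function
of independent signs that come from switchings. The central estimate,
Proposition~\ref{prop:char}, says that the characteristic function of $S(x)$
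decays rapidly up to exponentially large frequencies. It has two inputs.

The first is arithmetic: vectors $(M-x)^{-1}b$ stay away from the integer
lattice. This is proved in Section~\ref{sec:structure} by a volume estimate. We
treat the degree constraints as $n$ further linear equations for a binomial
random graph and carry them through the Fourier comparison of \cite{CJMS}.
They then repay the cost of conditioning on regularity, up to a factor $C^n$.
The second input is a local semicircle law without logarithmic losses, proved
in Section~\ref{sec:local}.

Section~\ref{sec:repulsion} turns these estimates into level repulsion. If $k$
eigenvalues are close to $E$, then all entries of $S$ are small at a nearby
complex point. The Poisson formula moves this to real energies, where each of
the $k(k+1)/2$ entries costs one small factor.

Section~\ref{sec:bulk} proves Theorem~\ref{thm:bulk}. In
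Section~\ref{sec:main} we show that the expected density of states changes
little between a small multiple of the mean spacing and the scale $e^{-cn}$.
Universality identifies its value, and repulsion of order two converts expected
counts into probabilities.

\section{Switchings and almost constant vectors}\label{sec:basic}

We use two known results. Consider a degree sequence $(d_i)$ on $N$ vertices
with even sum and mean $r(N-1)$, where $r$ is bounded away from $0$ and $1$ and
every $d_i$ is within $2$ of the mean. By McKay and Wormald \cite{MW}, the number
of graphs with these degrees is
\begin{equation}\label{eq:MW}
 (\sqrt2e^{1/4}+o(1))\big(r^r(1-r)^{1-r}\big)^{\binom N2}\prod_i\binom{N-1}{d_i}.
\end{equation}
Let $\Q$ be the law of the binomial random graph with edge probability
$p_0=d/(n-1)$. Conditioned on $A\one=d\one$ it equals $\P$, and \eqref{eq:MW}
gives
\begin{equation}\label{eq:regular}
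 \Q(A\one=d\one)\ge(c/\sqrt n)^n.
\end{equation}
Next, let $\xi$ have independent centered coordinates of variance one, bounded
by a constant. By \cite[Corollary~2.4]{RVHW}, for every fixed matrix $Q\neq0$
and vector $y$,
\begin{equation}\label{eq:smallball}
 \P\big(\|Q\xi-y\|<\tfrac12\|Q\|_\HS\big)\le2\exp(-c\|Q\|_\HS^2/\|Q\|^2).
\end{equation}

Call two disjoint vertex pairs \emph{switchable} if the $2\times2$ block of $A$
between them is a permutation matrix. Exchanging the two permutation matrices
preserves all degrees. Fix a family of blocks that share no edge. Given which
of them are switchable, and given all entries outside the switchable ones,
their orientations are therefore independent and uniform.

\begin{lemma}\label{lem:basic}
There are $L\ge1$ and $\tau>0$, depending only on $\alpha$, such that each of
the following has probability at least $1-e^{-cn}$.
\begin{enumerate}[label=\textup{(\roman*)}]
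\item $\|B\|\le L\sqrt n$.
\item A given vertex pair is switchable with at least $\tau n$ members of a given
family of at least $n/10$ pairs, all these pairs being disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix a balanced bipartition and condition $\Q$ on the edges across it. Expose
each part one vertex at a time. A vertex with $j\ge1$ unexposed pairs receives
degree $d$ with probability at most $C/\sqrt j$. So the conditional probability
of $A\one=d\one$ is at most $(C/\sqrt n)^n$. By \eqref{eq:regular},
$\P\le C^n\Q$ on events determined by the crossing edges. Under $\Q$, Hoeffding's
inequality and a net show that the crossing part of $A-p_0(\one\one^T-I)$ has
norm above $L'\sqrt n$ with probability at most $e^{(C-cL'^2)n}$. For large $L'$
we can take a union over all bipartitions. The average of the crossing parts
is a multiple of $A-p_0(\one\one^T-I)$ by a factor at least $1/2$, and this
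matrix is within $2$ of $B$ in norm.

(ii) Condition on whether the given pair is an edge. Every choice of its two
neighborhoods leaves a degree sequence with the same sum and with entries in
$\{d-2,d-1,d\}$. On these three values $\log\binom{n-3}{\cdot}$ is affine up to
$O(1/n)$. By \eqref{eq:MW}, the numbers of completions agree up to a constant
factor. Hence the law of the two rows is at most $Cn$ times that of two
independent Bernoulli rows of the same density. Apply Chernoff's inequality.
\end{proof}

A unit vector $w$ is \emph{$\nu$-spread} if there are sets $P,P'$ of size at least
$\nu n$ such that $\nu\le\sqrt n(w_i-w_j)\le1/\nu$ for all $i\in P$, $j\in P'$.

\begin{lemma}\label{lem:spread}
There is $\nu=\nu(\alpha)\in(0,1)$ with the following property. Fix
$\Sigma\subset[n]$ with $|\Sigma|\ge n/3$. With probability at least
$1-e^{-cn}$, every unit vector $w\perp\one$ that satisfies
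$\|((B-x)w)_\Sigma\|\le\nu\sqrt n$ for some $|x|\le2L\sqrt n$ is $\nu$-spread.
\end{lemma}

\begin{proof}
First fix $x$ and a unit vector $w\perp\one$. The mean of $(w_j-w_{j'})^2$ over
all pairs is $2/(n-1)$, so some $\lfloor n/40\rfloor$ disjoint pairs satisfy
$\sum(w_j-w_{j'})^2\ge1/21$. Choose at least $n/10$ further disjoint pairs
$\{i,i'\}$ in $\Sigma$. By Lemma~\ref{lem:basic}(ii) we may assume that each pair
of the first family is switchable with $\tau n$ pairs of the second. The
differences $((B-x)w)_i-((B-x)w)_{i'}$ form a vector $Q\xi-y$ in the orientation
signs. The rows of $Q$ have disjoint supports, so $\|Q\|^2\le2$, while
$\|Q\|_\HS^2\ge\tau n/21$. By \eqref{eq:smallball} there is $c'>0$ with
\[
 \P\big(\|((B-x)w)_\Sigma\|\le c'\sqrt n\big)\le e^{-c'n}.
\]

Consider the unit vectors in $\one^\perp$ within distance $r$ of a vector that
is constant outside $\lceil\delta n\rceil$ coordinates. They have a $3r$-net of
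unit vectors in $\one^\perp$ of size
$\binom n{\lceil\delta n\rceil}(3/r)^{\lceil\delta n\rceil}$. Take also a grid
for $x$ of spacing $r\sqrt n$. Choose $r$ with $(9L+1)r\le c'/2$ and then choose
$\delta$ small. A union bound and Lemma~\ref{lem:basic}(i) exclude all these
vectors when $\nu\le c'/2$.

For any other unit vector in $\one^\perp$, the largest
$\lfloor\delta n/2\rfloor$ coordinates exceed the smallest
$\lfloor\delta n/2\rfloor$ by at least $r/\sqrt n$. At most $\delta n/8$
coordinates exceed $\sqrt{8/(\delta n)}$ in absolute value. Removing them gives
$P$ and $P'$.
\end{proof}

\section{Arithmetic structure}\label{sec:structure}

Put $\tau_0=\min\{\tau,\nu,1/40\}$ and $m=\lfloor\tau_0n\rfloor$. A
\emph{monotone matching} $\mathfrak p$ consists of two disjoint sets
$\{i_1<\dots<i_m\}$ and $\{j_1<\dots<j_m\}$. There are at most $3^n$ of them. We
write $D_{\mathfrak p}w=(w_{i_l}-w_{j_l})_{l\le m}$, so that
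$\|D_{\mathfrak p}\|=\sqrt2$. The next result bounds a least common denominator
in the sense of \cite{RV}, applied to coordinate differences as in \cite{Tran}.

\begin{theorem}\label{thm:structure}
For each $k$ there are $\mu,c_0>0$, depending only on $\alpha$ and $k$, such that
the following holds with probability at least $1-e^{-cn}$. Let $w$ be a
$\nu$-spread unit vector, let $|x|\le2L\sqrt n$, and suppose that $(B-x)w$ lies
in the span of $2k$ vectors from $\{0,\pm1\}^n$. Then, for every monotone
matching $\mathfrak p$,
\[
 \|tD_{\mathfrak p}w\|_\T\ge\mu\min\{t,\sqrt n\}\qquad(0\le t\le e^{c_0n}).
\]
\end{theorem}

It is important below that $C$ and $c$ do not depend on $\mu$. The exponent
$c_0\le1$ is chosen after $\mu$, and $n$ is large in terms of both.

\subsection{Reduction to a volume estimate}
Let $t_0=\nu\sqrt n/2$ and $\gamma=\nu\sqrt{\tau_0}/4$. For an integer
$t\in[t_0,2e^{c_0n}]$ put
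\[
 \beta=\mu/(4t),\qquad\varepsilon=\beta\sqrt n,\qquad\text{so that}\quad
 e^{-2c_0n}\le\beta\le\varepsilon\le\mu/\nu.
\]
Given monotone matchings $\mathfrak p,\mathfrak q$, let $\Omega$ be the set of
$v\in\R^n$ such that
\begin{equation}\label{eq:Omega}
 \|v\|\le2,\quad\|tD_{\mathfrak p}v\|_\T\le2\mu\sqrt n,\quad
 \|\theta D_{\mathfrak q}v\|_\T\ge\min\{\gamma|\theta|,\mu\sqrt n/2\}
 \text{ for }|\theta|\le t/2.
\end{equation}

\begin{proposition}\label{prop:volume}
For every $x\in\R$ and $b\in\R^n$,
\[
 \int_\Omega\P\big(\|(B-x)v-b\|\le4L\varepsilon\sqrt n\big)\,dv\le C^n\mu^m\beta^n.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
It suffices to show that $\|tD_{\mathfrak p}w\|_\T>\mu\sqrt n$ for
$t\in[t_0,e^{c_0n}]$. Indeed, if $0<t<t_0$, an integer multiple $jt$ lies in
$[t_0,2t_0]$, and the triangle inequality gives
$\|tD_{\mathfrak p}w\|_\T\ge\mu\sqrt n/j\ge\mu t$.

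Assume that $\|B\|\le L\sqrt n$ and that this fails for some $w$ and $x$. Let
$t_*\ge t_0$ be least such that $\|t_*D_{\mathfrak p}w\|_\T\le\mu\sqrt n$ for some
$\mathfrak p$, and put $t=\lceil t_*\rceil$. Let $\mathfrak q$ match subsets of the
two sets that show $w$ to be spread. For $0\le\theta\le t_0$, the coordinates of
$\theta D_{\mathfrak q}w$ lie in $[\theta\nu/\sqrt n,1/2]$, so
$\|\theta D_{\mathfrak q}w\|_\T\ge2\gamma\theta$. For $t_0\le\theta<t_*$ this
distance exceeds $\mu\sqrt n$, by minimality. Hence, for small $\mu$, the ball of
radius $\varepsilon$ about $w$ lies in $\Omega$.

Round $x$ and $(B-x)w$, with error at most $\varepsilon$, to points $x_0$ and $b$
of deterministic nets. There are at most $3^{2kn}(C/\beta)^{2k+1}$ choices. Every
$v$ in the ball satisfies $\|(B-x_0)v-b\|\le4L\varepsilon\sqrt n$, and the ball has
volume at least $\beta^n$. By Markov's inequality and
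Proposition~\ref{prop:volume}, this has probability at most $C^n\mu^m$ for each
$(t,\mathfrak p,\mathfrak q,x_0,b)$. There are at most $C^{kn}$ such tuples.
Choose $\mu$ small.
\end{proof}

\subsection{One lazy row}
Let $J$ be the set of the $2m$ vertices of $\mathfrak q$, and fix $v\in\Omega$. Let
$y\in\{0,\pm1\}^J$ have independent coordinates, each equal to $1$ and to $-1$
with probability $\vartheta/2$, where $\vartheta=\alpha(1-\alpha)$. Their
characteristic function $\phi(u)=1-2\vartheta\sin^2\pi u$ satisfies
\begin{equation}\label{eq:lazy}
 |1-p_0+p_0e(u)|\le\phi(u)\le\exp(-8\vartheta\|u\|_\T^2).
\end{equation}
For $s\in\R^J$ define
\begin{gather*}
 \omega(y)=e^{-\pi\langle y,v_J\rangle^2/\varepsilon^2}\one_{\{\langle y,\one\rangle=0\}},
 \qquad\widehat\omega(s)=\E\,\omega(y)e(\langle y,s\rangle),\\
 \Gamma(\theta,\theta')=\theta v_J+\theta'\one,\qquad
 \Delta(s)=\min\{\|s+\Gamma(\theta,\theta')\|_\T:|\theta|\le t/4,\ \theta'\in\T\}.
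\end{gather*}
Part (ii) below is a form of the conditioned Littlewood--Offord theorem of
\cite{CJMS}.

\begin{lemma}\label{lem:row}
\textup{(i)} $0\le\widehat\omega(s)\le C\beta\exp(-c\min\{\Delta(s)^2,\mu^2n\})$.

\textup{(ii)} There is $c_*=c_*(\alpha)\in(0,1)$ such that every subspace
$V\subset\R^J$ of codimension $r$ satisfies
$\E\,\omega(y)\one_{\{\dist(y,V)^2\le c_*r\}}\le C\beta e^{-c_*r}$.
\end{lemma}

\begin{proof}
We have $\|\theta D_{\mathfrak q}v\|_\T\le\sqrt2\|\Gamma(\theta,\theta')\|_\T$ and
$\sqrt{|J|}\,\|\theta'\|_\T\le\|\Gamma(\theta,\theta')\|_\T+2|\theta|$. So
\eqref{eq:Omega} gives, for $|\theta|\le t/2$,
\begin{equation}\label{eq:sep}
 \|\Gamma(\theta,\theta')\|_\T\le\mu\sqrt n/4\ \Longrightarrow\
 |\theta|+\sqrt n\|\theta'\|_\T\le C\|\Gamma(\theta,\theta')\|_\T.
\end{equation}

(i) Fourier inversion gives
\[
 \widehat\omega(s)=\int_\R\int_\T\varepsilon e^{-\pi\varepsilon^2\theta^2}
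 \prod_{j\in J}\phi(s_j+\theta v_j+\theta')\,d\theta'\,d\theta\ge0.
\]
The range $|\theta|>t/4$ contributes at most $e^{-c\mu^2n}$. Let
$(\theta_0,\theta_0')$ attain $\Delta(s)$. For $|\theta|\le t/4$, the quantity
$\|s+\Gamma(\theta,\theta')\|_\T$ is at least $\Delta(s)$, and it is at least
$\frac12\|\Gamma(\theta-\theta_0,\theta'-\theta_0')\|_\T$. By \eqref{eq:sep} its
square is at least
\[
 \tfrac12\Delta(s)^2+c\min\{(\theta-\theta_0)^2+n\|\theta'-\theta_0'\|_\T^2,\ \mu^2n\}.
\]
Thus $\widehat\omega(s)\le C\beta e^{-c\Delta(s)^2}+2e^{-c\mu^2n}$. This proves (i),
since $\beta\ge e^{-2c_0n}$.

(ii) If $r\ge\mu^2n/64$, use $\omega\le1$ and \eqref{eq:smallball}. The resulting
bound $2e^{-cr}$ is at most $\beta e^{-cr/2}$ when $c_0$ is small. The case $r=0$
follows from (i). Otherwise let $s$ have density $e^{-\pi\|s\|^2}$ on $V^\perp$, so
that
\[
 \E\,\omega(y)e^{-\pi\dist(y,V)^2}=\E_s\widehat\omega(s).
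\]
We claim that $\P(\Delta(s)\le c'\sqrt r)\le Ce^{-cr}$ for a small constant $c'$.
Given this, (i) bounds the last display by $C\beta e^{-cr}$, and (ii) follows for
small $c_*$.

Outside probability $e^{-cr}$ we have $\|s\|\le\sqrt r$. If also
$\Delta(s)\le c'\sqrt r$, then \eqref{eq:sep} gives
$|\theta_0|+\sqrt n\|\theta_0'\|_\T\le C\sqrt r$. Hence
$\|s+a\|_\T\le2c'\sqrt r$ for one of $C/c'^2$ deterministic points $a$. For fixed
$a$, the function $\|s+a\|_\T$ is $1$-Lipschitz in $s$, and
\[
 \E\|s+a\|_\T^2\ge\sum_j\frac{1-e^{-2\pi^2\operatorname{Var}s_j}}{2\pi^2}\ge cr.
\]
Gaussian concentration proves the claim.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:volume}}
Let $I=[n]\setminus J$, and let $Y$ be the $I\times J$ matrix whose rows $y_i$ are
independent copies of $y$. Write $(B-x)v-b=Av-z$, with $z$ deterministic. By
\eqref{eq:regular}, the probability in the proposition is at most
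\[
 (C\sqrt n)^n\,\E_\Q\,e^{-\pi\|Av-z\|^2/\varepsilon^2}\one_{\{A\one=d\one\}}.
\]
Expand the Gaussian and the indicator as Fourier integrals over $u\in\R^n$ and
$s\in\T^n$. The edge $ij$ contributes the factor
$1-p_0+p_0e(u_iv_j+u_jv_i+s_i+s_j)$. Bound its modulus by \eqref{eq:lazy} if the
edge joins $I$ to $J$, and by one otherwise. Undoing the Fourier expansion gives
the bound
\begin{equation}\label{eq:comparison}
 (C\sqrt n)^n\,\E\Big[\prod_{i\in I}\omega(y_i)\;
 e^{-\pi\|Y^Tv_I\|^2/\varepsilon^2}\,\one_{\{Y^T\one=0\}}\Big].
\end{equation}
Choose disjoint sets $I_1,I_2\subset I$ of size $\lfloor n/4\rfloor$ that avoid the
vertices of $\mathfrak p$. Let $Y_1$ consist of the rows in $I_1$, and let $\Omega'$
be the projection of $\Omega$ to the coordinates outside $I_1$. We integrate
\eqref{eq:comparison} in four steps.

\emph{The coordinates in $I_1$.} Bound the indicator of $\|v_{I_1}\|\le2$ by
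$e^{4\pi n-\pi n\|v_{I_1}\|^2}$. For fixed $Y$ and fixed remaining coordinates, the
Gaussian integral gives
\[
 \int_{\|v_{I_1}\|\le2}e^{-\pi\|Y^Tv_I\|^2/\varepsilon^2}dv_{I_1}
 \le C^nn^{-|I_1|/2}\,\mathcal D^{-1/2},\qquad
 \mathcal D=\det\Big(\mathrm{Id}+\frac{Y_1^TY_1}{n\varepsilon^2}\Big).
\]

\emph{The rows in $I_2$.} Given the other rows, $Y^T\one=0$ prescribes the sum of
these rows. Their contribution is therefore at most
$\int_{\T^J}\widehat\omega^{|I_2|}$. The surface
$\{\Gamma(\theta,\theta'):|\theta|\le t/4\}\subset\T^J$ has a $1$-net of size
$Ct\sqrt n\le C^n$, and $\Delta(s)^2\ge\frac12\min_a\|s+a\|_\T^2-1$, where $a$ runs
over the net. By Lemma~\ref{lem:row}(i),
\[
 \int_{\T^J}\widehat\omega^{|I_2|}
 \le(C\beta)^{|I_2|}\big(C^nn^{-|J|/2}+e^{-c\mu^2n^2}\big)
 \le C^n\beta^{|I_2|}n^{-|J|/2}.
\]

\emph{The rows in $I_1$.} Read them in order. If the rows accepted so far span a
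space $V$ of codimension $j$, accept the next row when its squared distance to
$V$ exceeds $c_*j$. If the final codimension is $r$, the Gram determinant of the
accepted rows gives
\[
 \mathcal D\ge\prod_{j=r+1}^{|J|}\frac{c_*j}{n\varepsilon^2}
 \ge C^{-n}\varepsilon^{-2(|J|-r)}.
\]
At least $|I_1|-|J|\ge n/6$ rows are rejected, each at codimension at least $r$. By
Lemma~\ref{lem:row}, the conditional weight of an acceptance is at most $C\beta$,
and that of a rejection is at most $C\beta e^{-c_*r}$. Summing over the at most
$2^n$ patterns gives
\[
 \E\Big[\mathcal D^{-1/2}\prod_{i\in I_1}\omega(y_i)\Big]
 \le C^n\beta^{|I_1|}\varepsilon^{|J|}\max_{r\ge0}\big(e^{-c_*n/6}/\varepsilon\big)^r
 \le C^n\beta^{|I_1|}\varepsilon^{|J|},
\]
provided $c_0\le c_*/12$. Every other row contributes $\widehat\omega(0)\le C\beta$.

\emph{The remaining coordinates.} The indicator of $\Omega'$ at $v'$ is at most
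\[
 e^{8\pi n}\exp\big(-\pi n\|v'\|^2-\pi\|tD_{\mathfrak p}v'\|_\T^2/\mu^2\big).
\]
Under the Gaussian law proportional to $e^{-\pi n\|v'\|^2}$, the coordinates of
$tD_{\mathfrak p}v'$ are independent, with variance $t^2/(\pi n)\ge c$. Their
densities modulo one are bounded by $C$. Hence
$\operatorname{vol}\Omega'\le C^n\mu^mn^{-(n-|I_1|)/2}$.

The product of these bounds is
$C^nn^{n/2}\cdot n^{-n/2}\mu^m\cdot\beta^{|I|}(\varepsilon/\sqrt n)^{|J|}
=C^n\mu^m\beta^n$. \qed

\section{Conditional structure and the local law}\label{sec:local}

\subsection{The Schur complement}
Fix $k\ge1$. For $j\le n/2$ put
$h_j=(\mathbf e_{2j-1}-\mathbf e_{2j})/\sqrt2$. Let $U$ have columns
$h_1,\dots,h_k$, and set $\mathcal J_1=\{j:k<j\le n/4\}$ and
$\mathcal J_2=\{j:n/4<j\le n/2\}$. For $a\le k$, let $T_a$ be the set of $j>k$ such
that the pairs with indices $a$ and $j$ are switchable. Let $\mathcal F$ expose the
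sets $T_a$ and all entries outside these switchable blocks. Then
\[
 B=B_0+\sum_{a\le k}\sum_{j\in T_a}\xi_{aj}(h_ah_j^T+h_jh_a^T),
\]
where $B_0$ is $\mathcal F$-measurable and the $\xi_{aj}$ are conditionally
independent uniform signs.

Let $M$ be the compression of $B$ to $\mathcal H=\{\one,h_1,\dots,h_k\}^\perp$. Both
$M$ and $U^TBU$ are $\mathcal F$-measurable. The projection $y_a$ of $Bh_a$ to
$\mathcal H$ is an $\mathcal F$-measurable vector plus $\sum_{j\in T_a}\xi_{aj}h_j$.
The Schur complement formula reads
\begin{equation}\label{eq:schur}
 S(z):=\big(U^T(B-z)^{-1}U\big)^{-1}
 =U^TBU-z-\big(\langle y_a,(M-z)^{-1}y_b\rangle\big)_{a,b\le k}.
\end{equation}
The right side also defines $S(x)$ for real $x$ outside the spectrum of $M$.

Call the exposure \emph{good} if the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item $\|M\|\le L\sqrt n$, and $|T_a\cap\mathcal J_i|\ge m$ for all $a$ and $i$.
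\item Let $|x|\le2L\sqrt n$ and $w\in\mathcal H$ with $\|w\|\le e^{c_0n}$. If $(M-x)w$
lies in the span of $k$ vectors $\sum_{j\in\mathcal J_2}\delta_jh_j$ with
$\delta_j\in\{0,\pm1\}$, then
$\|D_{\mathfrak p}w\|_\T\ge\mu\min\{\|w\|,\sqrt n\}$ for all $\mathfrak p$.
\end{enumerate}
For real $x$ and $t>0$, put
\[
 W_t=\frac{t^2}{(M-x)^2+t^2},\qquad
 \mathcal N(x,t)=\sum_{i\ge2}\frac{t^2}{(\lambda_i-x)^2+t^2}.
\]
Interlacing gives $\tr W_t\ge\mathcal N(x,t)-2k$.

\begin{lemma}\label{lem:good}
The exposure is good with probability at least $1-e^{-cn}$. On a good exposure,
for every $a\le k$ and every fixed $y\in\mathcal H$,
\[
 \P\Big(\Big\|W_t^{1/2}\Big(y+\sum_{j\in T_a\cap\mathcal J_2}\xi_{aj}h_j\Big)\Big\|^2
 <c\tr W_t\ \Big|\ \mathcal F\Big)\le2e^{-c\tr W_t}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:basic} gives (G1). For $w\ne0$ as in (G2), the vector
$(B-x)w-(M-x)w$ is a combination of $h_1,\dots,h_k$. So $(B-x)w$ vanishes on
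$\Sigma=\{2k+1,\dots,2\lfloor n/4\rfloor\}$. Apply Lemma~\ref{lem:spread} and then
Theorem~\ref{thm:structure} to $w/\|w\|$, with $t=\|w\|$.

Every unit eigenvector $u$ of $M$ is covered by (G2), and any $m$ of the pairs
$(2j-1,2j)$ form a monotone matching. Hence
$\sum_{j\in T_a\cap\mathcal J_2}\langle u,h_j\rangle^2\ge\mu^2/2$. It follows that
$\sum_{j\in T_a\cap\mathcal J_2}\|W_t^{1/2}h_j\|^2\ge\frac12\mu^2\tr W_t$. Since
$\|W_t\|\le1$, the claim follows from \eqref{eq:smallball}.
\end{proof}

\subsection{The local law}
Let $H=B/(\sigma\sqrt n)$ and $R=(H-\zeta)^{-1}$. A \emph{pair vector} is a vector
$h=(\mathbf e_i-\mathbf e_j)/\sqrt2$ with $i\ne j$. We write
$R_{hh}=\langle h,Rh\rangle$, and $\avg$ is the average over pair vectors. Since
$(n-1)\avg hh^T$ is the projection onto $\one^\perp$,
\[
 \m(\zeta):=\avg R_{hh}=\frac1{n-1}\sum_{i\ge2}\frac1{\lambda_i/(\sigma\sqrt n)-\zeta}.
\]
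Let $\msc$ be the root of $1+\zeta u+u^2=0$ in the upper half-plane. The next
proof descends through the scales, in the spirit of \cite{ESY,CMS}.

\begin{proposition}\label{prop:local}
Let $x\in\mathcal B_\kappa$, $1\le K\le n$, $t=K/\sqrt n$ and
$\zeta=(x+\ii t)/(\sigma\sqrt n)$. For all $q,u\ge1$ and every pair vector $h$,
\[
 \P(|\m-\msc|>K^{-1/4})\le C_qK^{-q},\qquad
 \P(|R_{hh}|>u)\le C_qK^{-q}+Ce^{-cu}.
\]
\end{proposition}

In this range $c\le\Im\msc\le1$ and $\Im(1/\msc)\le-c$. As
$\mathcal N(x,t)=(n-1)\Im\zeta\,\Im\m$, the proposition implies
\begin{equation}\label{eq:count}
 \P\big(cK\le\mathcal N(x,K/\sqrt n)\le CK\big)\ge1-C_qK^{-q}.
\end{equation}
In particular, $N(x,r/\sqrt n)$ has bounded moments for each fixed $r$, because it
is at most $2\mathcal N(x,K/\sqrt n)$ for all $K\ge r$.

\begin{proof}
We may assume that $K$ is large. Put $\eta=\Im\zeta$, so that $n\eta\ge K$. For a small
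constant $c'$, let
\[
 \mathcal E_t=\{\|B\|\le L\sqrt n,\ \ \mathcal N(x,s)\ge c's\sqrt n
 \text{ for all }s\in[t,\sqrt n]\}.
\]

\emph{Step 1: moments of $R_{hh}$.} By symmetry take $h=h_1$ and $k=1$. For
$s\ge t$ we have $W_t\succeq(t/s)^2W_s$. The imaginary part of \eqref{eq:schur} gives
\[
 \sigma\sqrt n/|R_{hh}|\ge t+ts^{-2}\langle y_1,W_sy_1\rangle.
\]
Take $s=ut\le\sqrt n$. By Lemma~\ref{lem:good}, the probability that $\mathcal E_t$
holds and $\langle y_1,W_sy_1\rangle<cs\sqrt n$ is at most $3e^{-cu}$. Otherwise, on
$\mathcal E_t$, we have $|R_{hh}|\le Cu$. When $ut>\sqrt n$, this last bound always
holds. Hence
\begin{equation}\label{eq:Rtail}
 \P(\mathcal E_t,\ |R_{hh}|>u)\le Ce^{-cu}.
\end{equation}
By Jensen's inequality, $X_1=1+\one_{\mathcal E_t}\avg|R_{hh}|^2$ has bounded moments
of all orders.

\emph{Step 2: the self-consistent equation.} For $h=(\mathbf e_i-\mathbf e_j)/\sqrt2$,
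let $\chi_l=A_{il}-A_{jl}$ for $l\ne i,j$, and let $\chi_i=\chi_j=0$. The resolvent of
the compression of $H$ to $h^\perp$ is $R'=R-Rhh^TR/R_{hh}$, and
\begin{equation}\label{eq:tworow}
 \frac1{R_{hh}}=-\frac{A_{ij}}{\sigma\sqrt n}-\zeta
 -\frac{\langle\chi,R'\chi\rangle}{2\sigma^2n}.
\end{equation}
The trace norm of $R-R'$ is $\Im R_{hh}/(\eta|R_{hh}|)\le1/\eta$. Put
$\Lambda=\|R\|_\HS+1/\eta$. Then $\|R'\|_\HS\le\Lambda$ and
$\Lambda^2\le Cn^2(1+|\m|)/K$.

Choose $h$ uniformly, and match the entries $+1$ of $\chi$ to its entries $-1$ by a
uniform bijection. Condition on $h$, the unordered matching, $A_{ij}$, the sums
$A_{il}+A_{jl}$, and the graph on the other vertices. This fixes $R'$ and leaves
$\chi=\sum\pm(\mathbf e_u-\mathbf e_v)$, summed over the matched pairs, with independent
signs. Hence
\[
 \langle\chi,R'\chi\rangle=\sum_l\chi_l^2R_{ll}-2\sum_{\{u,v\}}R_{uv}+Z+O(1/\eta),
\]
where $Z$ is a centered Rademacher chaos of order two with conditional variance at
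most $C\|R'\|_\HS^2$. By hypercontractivity and Jensen's inequality,
$X_2=1+\E(|Z|^2/\|R'\|_\HS^2\mid A)$ has bounded moments of all orders.

Now fix $A$ with $\|B\|\le L\sqrt n$. By Cauchy--Schwarz, the mean square of
$\sum_{\{u,v\}}R_{uv}$ over the bijection is at most $\|R\|_\HS^2$. Let
$r=(R_{ll})_l$. Since $B_{il}^2=\sigma^2+(1-2p)B_{il}$,
\[
 \sum_l\chi_l^2r_l=2\sigma^2\tr R+(1-2p)\big((Br)_i+(Br)_j\big)
 -2(B\diag(r)B)_{ij}-A_{ij}(r_i+r_j).
\]
Each of the last three terms has mean square at most $C\|r\|^2\le C\Lambda^2$ over
$i\ne j$. Also $|\tr R-n\m|\le2/\eta$. Thus \eqref{eq:tworow} gives
\[
 \avg|R_{hh}^{-1}+\zeta+\m|^2\le CX_2(1+|\m|)/K.
\]
The average of $R_{hh}(R_{hh}^{-1}+\zeta+\m)$ is
$1+\zeta\m+\m^2=(\m-\msc)(\m-1/\msc)$, and the last factor has modulus at least $c$.
On $\mathcal E_t$ we have $|\m|^2\le X_1$, so Cauchy--Schwarz yields
$|\m-\msc|^2\le CX_1^2X_2/K$. Therefore
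\begin{equation}\label{eq:onescale}
 \P(\mathcal E_t,\ |\m-\msc|>K^{-1/4})\le C_qK^{-q}.
\end{equation}

\emph{Step 3: removal of $\mathcal E_t$.} Suppose that $\|B\|\le L\sqrt n$, and that
$|\m-\msc|\le(2^jK)^{-1/4}$ at every scale $2^jt\le\sqrt n$ with $j\ge1$. Then
$\mathcal E_t$ holds if $c'$ is small. For $s\ge\sqrt n/2$ this follows from the norm
bound. For smaller $s$, use $\mathcal N(x,s)\ge\mathcal N(x,s')/4$ with
$s'=2^jt\in(s,2s]$. So we may apply \eqref{eq:onescale} at the largest dyadic scale
where the estimate fails, and sum over the scales. This proves the first assertion
and shows that $\P(\mathcal E_t^c)\le C_qK^{-q}$. The second assertion follows from
\eqref{eq:Rtail}.
\end{proof}

\section{Level repulsion}\label{sec:repulsion}

Put $c_1=c_0/4$ and $D=k(k+1)/2$. For $|x|\le2L\sqrt n$, let
$\mathcal G_x\in\mathcal F$ be the event that the exposure is good and $M$ has no
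eigenvalue within $e^{-2c_1n}$ of $x$.

\subsection{The characteristic function}

\begin{proposition}\label{prop:char}
Let $\Theta$ be a real symmetric $k\times k$ matrix with
$t=\|\Theta\|_\infty\le e^{c_1n}$, and let
$\varphi_x(\Theta)=\E\,\one_{\mathcal G_x}e(\tr\Theta S(x))$. Then
\[
 |\varphi_x(\Theta)|\le Ce^{-c\min\{t^2,n\}}.
\]
If $x\in\mathcal B_\kappa$ and $t\le\sqrt n$, then also
$|\varphi_x(\Theta)|\le C_q(1+t\sqrt n)^{-q}$ for every $q$.
\end{proposition}

\begin{proof}
Assume $t>0$. Condition on $\mathcal F$, on the event $\mathcal G_x$, and write
$\varphi$ for the conditional characteristic function. Choose $a,b$ with
$|\Theta_{ab}|=t$. We decouple the signs indexed by $\mathcal J_1$ from those indexed
by $\mathcal J_2$, as in \cite{CTV,CJMS2}. Let $\xi'$ be an independent copy of the
latter, and put
\[
 v=\sum_{b'\le k}\Theta_{ab'}\sum_{l\in T_{b'}\cap\mathcal J_2}(\xi_{b'l}-\xi'_{b'l})h_l,
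 \qquad w=2\sqrt2\,(M-x)^{-1}v.
\]
The difference between the values of $\tr\Theta S(x)$ at $\xi$ and at $\xi'$ is affine
in the signs indexed by $\mathcal J_1$. The coefficient of $\xi_{aj}$ in it is
$-(w_{2j-1}-w_{2j})/2$. So Cauchy--Schwarz gives
\[
 |\varphi|^2\le\E\prod_{j\in T_a\cap\mathcal J_1}|\cos\pi(w_{2j-1}-w_{2j})|
 \le\E\exp\big(-2\mu^2\min\{\|w\|^2,n\}\big).
\]
Here we used (G1) and (G2); note that $\|w\|\le6k\sqrt n\,e^{3c_1n}\le e^{c_0n}$.

Since $t^2(M-x)^{-2}\succeq W_t$, we have $\|w\|\ge\|W_t^{1/2}v/\Theta_{ab}\|$.
Condition on all signs except the $\xi_{bl}$ and apply Lemma~\ref{lem:good}. As
$\tr W_t\le n$, we obtain $|\varphi|\le Ce^{-c\tr W_t}$. By (G1),
$\tr W_t\ge c\min\{t^2,n\}$, which gives the first bound. The second follows from
$\tr W_t\ge\mathcal N(x,t)-2k$ and \eqref{eq:count}.
\end{proof}

Esseen's inequality in dimension $D$ bounds $\P(\mathcal G_x,\ \|S(x)\|_\infty\le s)$ by
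$Cs^D\int_{\|\Theta\|_\infty\le1/s}|\varphi_x|$. For $s\ge e^{-c_1n}$ we deduce
\begin{equation}\label{eq:matrixball}
 \P(\mathcal G_x,\ \|S(x)\|_\infty\le s)\le e^{-cn}+
 \begin{cases}C(s/\sqrt n)^D,&x\in\mathcal B_\kappa,\\ Cs^D,&|x|\le2L\sqrt n.\end{cases}
\end{equation}

\subsection{From eigenvalues to small Schur complements}

\begin{proof}[Proof of Theorem~\ref{thm:repulsion}]
By monotonicity and Lemma~\ref{lem:basic}(i), we may assume that
$e^{-c_1n}\le\eta\le n^{-1/2}$ and $|E|\le L\sqrt n+1$. Suppose $N(E,\eta)\ge k$. Let
$V$ have as columns $k$ orthonormal eigenvectors in $\one^\perp$ with eigenvalues in
$[E-\eta,E+\eta]$. By Lemma~\ref{lem:spread} with $\Sigma=[n]$, we may assume that every
unit vector in their span is $\nu$-spread.

Relabel the vertices at random, choosing the pairs for $h_1,\dots,h_k$ in turn. At
step $a$, take a unit vector $u\in\R^k$ orthogonal to $V^Th_1,\dots,V^Th_{a-1}$. Since
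$Vu$ is spread, $|\langle u,V^Th_a\rangle|\ge\nu/\sqrt{2n}$ with probability at least
$\nu^2$. By Markov's inequality, $\|V^Th_a\|\le C/\sqrt n$ outside probability
$\nu^2/2$. When both hold at all $k$ steps, $|\det V^TU|\ge cn^{-k/2}$ and
$\|V^TU\|\le C/\sqrt n$, so
\begin{equation}\label{eq:overlap}
 s_{\min}(V^TU)\ge c/\sqrt n.
\end{equation}
Let $\mathcal A$ be the event that some such $V$ satisfies \eqref{eq:overlap} and that
the exposure is good. The law of the graph is invariant under relabeling, so
$\P(N(E,\eta)\ge k)\le C\P(\mathcal A)+Ce^{-cn}$.

Put $z=E+\ii\eta$. On $\mathcal A$,
\[
 \Im U^T(B-z)^{-1}U\succeq\frac{U^TVV^TU}{2\eta}\succeq\frac c{n\eta},
 \qquad\text{and hence}\qquad\|S(z)\|\le Cn\eta.
\]
For a nonzero $u\in\R^k$, the rational function $f=-\langle u,S(\cdot)u\rangle$ is real
on $\R$ and preserves the upper half-plane. The Poisson formula for the bounded
function $f/(f+\ii s)$ gives
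\[
 \int\frac{f(x)^2}{f(x)^2+s^2}\,P_z(dx)=\Re\frac{f(z)}{f(z)+\ii s}\le\frac{|f(z)|}s.
\]
Apply this to $u=\mathbf e_a$ and $u=\mathbf e_a+\mathbf e_b$. For a large constant
$C'$, the set of $x$ with $\|S(x)\|_\infty\le C'n\eta$ has $P_z$-measure at least $3/4$.
The set $|x-E|>10\eta$ has measure less than $1/10$. The points within $e^{-2c_1n}$ of
the spectrum of $M$ have measure at most $ne^{-c_1n}$. By Fubini's theorem,
\[
 \P(\mathcal A)\le2\sup_{|x-E|\le10\eta}\P(\mathcal G_x,\ \|S(x)\|_\infty\le C'n\eta).
\]
Both assertions now follow from \eqref{eq:matrixball}, with $\kappa/2$ in place of
$\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gaps}]
Two eigenvalues within $\eta$ of each other lie in $[E-\eta,E+\eta]$ for some
$E\in\eta\mathbb Z$. Let $c$ be the constant of Theorem~\ref{thm:repulsion} for $k=2$
and $\kappa/2$, and let $e^{-cn/3}\le\eta\le1/n$. In the bulk, a union bound gives
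$Cn^2\eta^2+e^{-cn/2}$. On $[-L\sqrt n,L\sqrt n]$ it gives $Cn^{7/2}\eta^2+e^{-cn/2}$.
Smaller $\eta$ follow by monotonicity. The remaining eigenvalue $d$ exceeds $L\sqrt n$.
\end{proof}

\section{Bulk universality}\label{sec:bulk}

We prove Theorem~\ref{thm:bulk} by comparing switchings with the Ornstein--Uhlenbeck
flow, an idea due to Bauerschmidt, Huang, Knowles and Yau \cite{BHKY}. In a dense graph
a positive fraction of the proposed switchings is not allowed, and we must show that
this causes no bias.

In this section all matrices act on $\one^\perp$ and are extended by zero. Put
$E_0=E/(\sigma\sqrt n)$, $\delta=1/100$ and $s_0=n^{-1+\delta}$. Passing to a
subsequence, we may assume that $E_0$ converges. Let $Z$ be the compression to
$\one^\perp$ of an independent GOE matrix with off-diagonal variance $1/n$, and let
\[
 H_s=e^{-s/2}H+\sqrt{1-e^{-s}}\,Z.
\]
We call an event \emph{likely} if it fails with probability $O(n^{-q})$ for every $q$.

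\subsection{A small Gaussian component}
We use the following case of \cite[Theorem~2.2]{LSY}. Let $V$ be a deterministic
symmetric $N\times N$ matrix of bounded norm. Suppose that its Stieltjes transform
satisfies $c\le\Im\m_V(x+\ii\eta)\le C$ for $|x|\le N^{-\delta}$ and
$N^{-1+\delta/2}\le\eta\le10$. Let $t$ be of order $N^{-1+\delta}$, and let $\rho_t$ be
the density of the free convolution of the spectral measure of $V$ with the semicircle
law of variance $t$. Then the correlation functions of $V+\sqrt t\,\mathrm{GOE}_N$ at
zero, rescaled by $N\rho_t(0)$, converge weakly to those of $\mathrm{Sine}_1$. This
implies convergence in law.

Take $N=n-1$, $V=e^{-s_0/2}H-E_0$ and $t=(1-e^{-s_0})N/n$. By
Proposition~\ref{prop:local} on a polynomial grid and by the norm bound, it is likely
that the hypothesis holds, and that $\m_V(z)=\msc(E_0+z)+o(1)$ in this region when
$\Im z\le1$. The Stieltjes transform of $\rho_t$ at $\ii y$ is the unique solution of
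$w=\m_V(\ii y+tw)$ in the upper half-plane. For $0<y\le t$, Rouch\'e's theorem places it
within $o(1)$ of $\msc(E_0)$. So $\pi\rho_t(0)=\Im\msc(E_0)+o(1)$, and the conclusion of
Theorem~\ref{thm:bulk} holds for the matrix $\sigma\sqrt nH_{s_0}$.

\subsection{Removing the Gaussian component}
Write $R=(H_s-E_0-\ii/n)^{-1}$ and $|R|=(R^*R)^{1/2}$.

\begin{lemma}\label{lem:apriori}
Uniformly in $s\le s_0$, it is likely that $\max_i|R|_{ii}\le n^{4\delta}$.
\end{lemma}

\begin{proof}
Let $\eta_0=n^{-1+2\delta}$. For real $u$,
\[
 \frac1{|u-\ii/n|}\le Cn^{2\delta}\Big(1+\sum_{\eta=2^j\eta_0\le1}\Im\frac1{u-\ii\eta}\Big),
\]
where $j\ge0$. The projection of $\mathbf e_i$ to $\one^\perp$ is
$\frac1n\sum_j(\mathbf e_i-\mathbf e_j)$. By convexity, it suffices to bound the
quadratic form of the resolvent of $H_s$ at $E_0+\ii\eta$ by $2n^{\delta/2}$ on all pair
vectors, for each of these $\eta$.

Write $H_s=e^{-s/2}(H+Z(e^s-1))$, where $Z(v)$ is a matrix Brownian motion. Let $G$ be
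the resolvent of $H+Z(v)$ at $e^{s/2}(E_0+\ii\eta)$, and let $\Lambda=\max_h|G_{hh}|$. By
Proposition~\ref{prop:local}, it is likely that $\Lambda\le\log^2n$ at time zero.
It\^o's formula gives
\[
 dG=-G\,dZ\,G+n^{-1}(G^2\tr G+G^3)\,dv.
\]
We have $|\tr G|\le n\Lambda$ and $\|Gh\|^2\le\Lambda/\eta_0$. Stop at time $2s_0$ or when
$\Lambda$ reaches $n^{\delta/2}$. Up to this time, the drift of each $G_{hh}$ is $O(1)$ and
its quadratic variation is $O(n^{-2\delta})$. By the exponential martingale inequality,
it is likely that $\Lambda$ stays below $n^{\delta/2}$.
\end{proof}

\begin{proposition}\label{prop:compare}
Fix $f(u)=P(u)/(1+u^2)^a$, where $P$ is a real polynomial of degree at most $2a-2$. Then
$\E\exp(\ii\tr f(n(H_s-E_0)))$ changes by $o(1)$ between $s=0$ and $s=s_0$.
\end{proposition}

\begin{proof}
Fix $s$ and $Z$. Regard the exponential as a function $\Psi$ of an arbitrary symmetric
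matrix $A$, through its compression to $\one^\perp$. Let $\partial_{ij}$ be the derivative
in the direction $\Delta_{ij}=\mathbf e_i\mathbf e_j^T+\mathbf e_j\mathbf e_i^T$. Then
$\sum_j\partial_{ij}\Psi=0$. Gaussian integration by parts gives
\begin{equation}\label{eq:OU}
 \frac d{ds}\E\Psi=\frac14\sum_{i,j}\E\big(\sigma^2\partial_{ij}^2\Psi-B_{ij}\partial_{ij}\Psi\big).
\end{equation}

By partial fractions, the trace in $\Psi$ is the real part of a linear combination of
the numbers $\tr(R/n)^b$ with $b\ge1$. Put $Q_b=n^{1-b}R^b$. A derivative of $\Psi$ of
order $r\le3$ is $n^{-r/2}$ times a sum of $O(1)$ products of $r$ entries of the $Q_b$ or
their conjugates. The coefficients are bounded and do not depend on the indices. All
derivatives are polynomially bounded, so we may restrict estimates to the likely event
that $\|B\|\le L\sqrt n$ and Lemma~\ref{lem:apriori} holds. Since $|Q_b|\preceq|R|$, on
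this event
\begin{equation}\label{eq:gram}
 (Q_b)_{ij}=\langle x_i,x_j'\rangle\quad\text{for vectors with}\quad
 \|x_i\|,\|x_j'\|\le n^{2\delta}.
\end{equation}
Thus derivatives of order $r$ are $O(n^{-r/2+4r\delta})$. This remains true after $O(1)$
entries of $A$ are changed by $O(1)$. Indeed, the resolvent identity preserves the bound
on the entries of $R$, and $\|R\mathbf e_i\|^2=n\Im R_{ii}$ then bounds those of $Q_b$.

Let $\bar A=\one\one^T-A$. For indices $i,j,k,l$ put
\[
 \chi=A_{ij}A_{kl}\bar A_{ik}\bar A_{jl},\qquad
 X=\Delta_{ij}+\Delta_{kl}-\Delta_{ik}-\Delta_{jl}.
\]
For distinct indices, $A\mapsto A-X$ is a bijection from the regular graphs with $\chi=1$
to those with $\chi=1$ after $j$ and $k$ are exchanged. Hence
$\sum\E\chi(\Psi(A-X)-\Psi(A))=0$, summed over distinct indices. Expand to second order
and restore the $O(n^3)$ other quadruples. This gives
\begin{equation}\label{eq:stein}
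 \sum_{i,j,k,l}\E\,\chi\big(\tfrac12\partial_X^2\Psi-\partial_X\Psi\big)=O(n^{5/2+12\delta}).
\end{equation}

Since $B\one=0$, we have $\bar AA\bar A=p(1-p)^2n^2\one\one^T+B^3$ and
$A\bar AA=p^2(1-p)n^2\one\one^T-B^3$. Therefore
\begin{align*}
 \sum\chi\,\partial_X\Psi
 &=2\sum_{i,j}\big(A_{ij}(\bar AA\bar A)_{ij}-\bar A_{ij}(A\bar AA)_{ij}\big)\partial_{ij}\Psi\\
 &=2\sum_{i,j}\big(\sigma^2n^2B_{ij}+(B^3)_{ij}\big)\partial_{ij}\Psi.
\end{align*}
The terms with $B^3$ contribute $O(n^{5/2+4\delta})$, because $\|B^3\|_\HS\le Cn^2$.

In the second-order sum, replace the four factors of $\chi$ one at a time by $p$ or
$1-p$. Each error contains one entry of $B$, say $B_{ij}$. Fix $k$ and $l$. By
\eqref{eq:gram} and tensor products, the remaining sum is a bounded combination of
expressions $n^{-1}\sum_{i,j}B_{ij}\langle u_i,u_j'\rangle$ with
$\max\|u_i\|\max\|u_j'\|\le n^{8\delta}$. Each is at most $\|B\|n^{8\delta}$. Hence
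\[
 \sum\chi\,\partial_X^2\Psi=\sigma^4\sum\partial_X^2\Psi+O(n^{5/2+8\delta})
 =4\sigma^4n^2\sum_{i,j}\partial_{ij}^2\Psi+O(n^{5/2+8\delta}).
\]
The mixed derivatives vanish on summation, since $\sum_j\partial_{ij}\Psi=0$.
Substituting in \eqref{eq:stein}, we find that \eqref{eq:OU} is $O(n^{1/2+12\delta})$. Its
integral up to $s_0$ is $o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
Let $f_0$ be continuous with compact support. By the Stone--Weierstrass theorem, for each
$\varepsilon>0$ some $f$ as in Proposition~\ref{prop:compare} satisfies
$|f-f_0|\le\varepsilon/(1+u^2)$. The linear statistic of $1/(1+u^2)$ is tight for $H_0$ by
\eqref{eq:count}. It is also tight for $H_{s_0}$, since the proposition compares the two
characteristic functions. So the proposition extends to $f_0$. The two point processes
therefore have the same limit.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

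Take $k=1$ in \eqref{eq:schur} and put $F(z)=1/S(z)=\langle h_1,(B-z)^{-1}h_1\rangle$. By
symmetry,
\[
 g(z):=\sqrt n\,\E\Im F(z)=\frac{\sqrt n}{n-1}\,\E\sum_{i\ge2}\Im\frac1{\lambda_i-z}.
\]
In particular, $\E N(E,\eta)\le2\eta\sqrt n\,g(E+\ii\eta)$.

\subsection{Regularity of the density of states}
For smooth Wigner matrices, Maltsev and Schlein \cite{MS} combined a regularity estimate
of the following kind with universality.

\begin{proposition}\label{prop:holder}
There is $c_2>0$ with the following property. Let $E\in\mathcal B_\kappa$ and
$0<\varepsilon\le1$. If $z,z'$ lie within $\varepsilon/\sqrt n$ of $E$ and have imaginary
parts at least $e^{-c_2n}$, then
\[
 g(z)\le C,\qquad|g(z)-g(z')|\le C\varepsilon^{1/4}+C/n.
\]
\end{proposition}

\begin{proof}
For $a>0$, the Poisson formula gives
\[
 I_a(z):=\Im\frac1{S(z)-\ii a}=\int\frac a{S(x)^2+a^2}\,P_z(dx).
\]
Taking $z=\ii y$ with $y\to\infty$ shows that the integrand has Lebesgue integral $\pi$.
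So the points $x\notin\mathcal B_{\kappa/2}$ contribute $O(n^{-3/2})$.

Let $a\ge a_0=e^{-3c_2n}$. The integrand is at most $1/a_0$. If $c_2$ is small, restricting
it to $\mathcal G_x$ changes $\E I_a(z)$ by an exponentially small amount. Now use
\[
 \frac a{S^2+a^2}=\pi\int_\R e^{-2\pi a|\theta|}e(\theta S)\,d\theta.
\]
By Proposition~\ref{prop:char}, the range $\sqrt n<|\theta|\le e^{c_1n}$ contributes at most
$Ce^{-cn}/a_0$. The range $|\theta|>e^{c_1n}$ is negligible because of the exponential
factor. Thus
\[
 \E I_a(z)=\pi\int_{\mathcal B_{\kappa/2}}\int_{|\theta|\le\sqrt n}
 e^{-2\pi a|\theta|}\varphi_x(\theta)\,d\theta\,P_z(dx)+O(n^{-3/2}),
\]
where $|\varphi_x(\theta)|\le C(1+|\theta|\sqrt n)^{-3}$. Since $I_a=\Im\big(F/(1-\ii aF)\big)$,
we also have $|I_{a_0}-\Im F|\le a_0|F|^2\le e^{-c_2n}$. It follows that $g(z)\le C$ and
\begin{equation}\label{eq:smooth}
 |g(z)-\sqrt n\,\E I_a(z)|\le Ca/\sqrt n+C/n.
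\end{equation}

For the second assertion we may assume $\varepsilon\le1/4$. Take $a=\varepsilon^{1/4}\sqrt n$
and $r=2\sqrt{\varepsilon/n}$. The quantity $I_a$ lies in $[0,1/a]$ and is a $1$-Lipschitz
function of $F$ on the upper half-plane. If $N(E,r)=0$, the spectral decomposition gives
$|F(z)-F(z')|\le C\sqrt\varepsilon\,\Im F(E+\ii r)$. By the first assertion,
$\P(N(E,r)\ge1)\le C\sqrt\varepsilon$. Therefore
\[
 \sqrt n\,\E|I_a(z)-I_a(z')|\le C\sqrt\varepsilon+C\varepsilon^{-1/4}\sqrt\varepsilon.
\]
Combine this with \eqref{eq:smooth} at $z$ and at $z'$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat arbitrary sequences $d,E,\varepsilon$. The eigenvalue $d$ is far from
the bulk, and $\Phi$ is a continuous distribution function, positive on $(0,\infty)$. So
Theorem~\ref{thm:bulk} settles the case where $\varepsilon$ is bounded below. Assume from now
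on that $\varepsilon\to0$ and $\varepsilon\ge e^{-cn}$, with $c$ small.

Let $\Lambda_n$ be the intensity measure of the point process in Theorem~\ref{thm:bulk}, and
put
\[
 G_n(w)=\int\Im\frac1{u-w}\,\Lambda_n(du)=\frac{n-1}{\rho(E)\sqrt n}\,g\big(E+w/\rho(E)\big).
\]
By \eqref{eq:count}, the number of points in a fixed interval has bounded second moment.
So $\Lambda_n$ converges vaguely to Lebesgue measure. By Proposition~\ref{prop:holder}, unit
intervals within $c'n$ of the origin have bounded $\Lambda_n$-measure, for a constant
$c'>0$. The total mass is less than $n$. Hence $G_n(w)\to\pi$ for every fixed $w$ in the
upper half-plane.

Compare the points $\varepsilon w$ and $\ii\varepsilon_0$ by Proposition~\ref{prop:holder}. Let
$n\to\infty$ and then $\varepsilon_0\to0$. This gives $G_n(\varepsilon w)\to\pi$ for every fixed
$w$. In other words, the Poisson integrals of the measures
$\varepsilon^{-1}\Lambda_n(\varepsilon\,\cdot)$ converge to one. By uniqueness in the Herglotz
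representation, these measures converge vaguely to Lebesgue measure. So
$N=N(E,\varepsilon/\rho(E))$ satisfies $\E N=(2+o(1))\varepsilon$.

Finally, \eqref{eq:count} and Theorem~\ref{thm:repulsion} with $k=2$ give
\[
 0\le\E N-\P(N\ge1)\le(\E N^2)^{1/2}\,\P(N\ge2)^{1/2}\le C\varepsilon^{3/2}.
\]
Thus $\P(N\ge1)=(2+o(1))\varepsilon=(1+o(1))\Phi(\varepsilon)$.

Inequality \eqref{eq:ST} follows from $\rho(0)=\sqrt n/(\pi\sigma)$, the bound
$\Phi(\varepsilon)\le2\varepsilon$ and monotonicity in $\varepsilon$, after decreasing $c$.
\end{proof}

\end{document}
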